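\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{Rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ls}{\lesssim}
\newcommand{\tv}{\tilde v}
\newcommand{\tm}{\tilde\mu}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{The Optimal Modulus of Continuity of Bourgain-Brezis Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $f\in L^n$, the equation $\dv Y=f$ has solutions in $L^\infty\cap\dot W^{1,n}$, but they cannot be chosen by a bounded linear operator. We determine how stably they can be chosen. A closed formula gives a solution whose dependence on $f$ is Lipschitz in $\dot W^{1,n}$ and has modulus of continuity $t(\log 1/t)^{1-1/n}$ in $L^\infty$. No choice of bounded solutions does better. Our solution also satisfies an inequality of Morrey type, so it is differentiable almost everywhere. The formula and the sharp modulus, with exponent $1-1/p$, extend to Hodge systems, to the Fefferman-Stein decomposition and to general homogeneous multipliers in every critical space $\dot F^{n/p}_{p,q}(\R^n)$, $1<p<\infty$.
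\end{abstract}

\noindent{\small{\bf Keywords.} Bourgain-Brezis inequality, divergence equation, Hodge systems, nonlinear selections, Bergman spaces.}\par
\noindent{\small{\bf MSC 2020.} 35F35, 42B35, 46E35, 46B80, 30H20}

\tableofcontents

\section{Introduction}

A classical inequality of Carleman embeds the Hardy space $\mathcal H^1(\D)$ in the Bergman space $\mathcal A^2(\D)$. Da Lio, Rivi\`ere and Wettstein \cite{DRW} strengthened it to
\begin{equation}\label{BBB}
\|f\|_{L^2(\D)}\le C\|f\|_{L^1+H^{-1/2}(S^1)},\qquad f\text{ holomorphic}.
\end{equation}
In dual form, \eqref{BBB} says that every $f\in\mathcal A^2(\D)$ can be written as
\begin{equation}\label{rep}
f(z)=\sum_{k\ge1}k\,\widehat u(k)z^{k-1}\qquad\text{with } u\in L^\infty\cap H^{1/2}(S^1).
\end{equation}
The obvious candidate for $u$, the primitive of $f$, is in general unbounded. Duality gives neither a formula for $u$ nor an estimate of how much $u$ must move when $f$ is perturbed. To measure this, we set, for a map $R$ from the unit ball of a normed space to $L^\infty$,
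\[
\md_R(t):=\sup\{\|Rv-R\tv\|_{L^\infty}:\ \|v\|,\|\tv\|\le1,\ \|v-\tv\|\le t\}.
\]
We also use the function
\[
\omega_p(t,\Lambda):=t\,\big[\log(e+\Lambda/t)\big]^{1-1/p},
\]
which is increasing in both variables and homogeneous of degree one.

\begin{thm}\label{berg}
There is a map $f\mapsto u_f$ from $\mathcal A^2(\D)$ to $C^0\cap H^{1/2}(S^1)$ satisfying \eqref{rep}, $u_0=0$ and
\[
\|u_f-u_g\|_{\dot H^{1/2}}\le C\|f-g\|_{L^2},\qquad
\|u_f-u_g\|_{L^\infty}\le C\omega_2\big(\|f-g\|_{L^2},\|f\|_{L^2}+\|g\|_{L^2}\big).
\]
Every map $R\colon f\mapsto u$ satisfying \eqref{rep} has $\md_R(t)\ge c\,t\sqrt{\log(1/t)}$ for small $t$.
\end{thm}

This is the one-dimensional case of a question that goes back to the following theorem. For bounded $\Omega$, we write $L^n_*(\Omega)$ for the functions in $L^n(\Omega)$ with mean zero, and we put $L^n_*(\R^n)=L^n(\R^n)$.

\begin{thm}[Bourgain and Brezis \cite{BB03}]\label{BB}
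Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain. For each $f\in L^n_*(\Omega)$ there is $Y\in C^0(\overline\Omega)\cap W^{1,n}_0(\Omega)$ with $\dv Y=f$ and $\|Y\|_{L^\infty}+\|\nabla Y\|_{L^n}\le C\|f\|_{L^n}$. Such a $Y$ cannot be chosen to depend linearly on $f$.
\end{thm}

We find the exact size of this failure of linearity. The solution we construct also recovers pointwise properties that hold in $W^{1,p}$ for $p>n$ and fail for general continuous maps in $W^{1,n}$, see \cite{Maly,MM}.

\begin{thm}\label{div}
Let $n\ge2$, and let $\Omega$ be $\R^n$ or a bounded John domain.
\begin{itemize}
\item[(i)] There is a map $f\mapsto Y_f$ from $L^n_*(\Omega)$ to $C_0(\Omega,\R^n)$ with $\dv Y_f=f$, $Y_0=0$ and
\begin{align}
\|\nabla Y_f-\nabla Y_g\|_{L^n}&\le C\|f-g\|_{L^n},\label{div1}\\
\|Y_f-Y_g\|_{L^\infty}&\le C\omega_n\big(\|f-g\|_{L^n},\|f\|_{L^n}+\|g\|_{L^n}\big).\label{div2}
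\end{align}
If $\Omega$ is bounded, then $Y_f\in W^{1,n}_0(\Omega)$.
\item[(ii)] Every map $R$ from the unit ball of $L^n_*(\Omega)$ to $L^\infty$ with $\dv Rf=f$ has $\md_R(t)\ge c\,t(\log 1/t)^{1-1/n}$ for small $t$.
\item[(iii)] If $\Omega=\R^n$, there is $F\ge0$ with $\|F\|_{L^n}\le C\|f\|_{L^n}$ such that, for all $x$ and $r$,
\begin{equation}\label{morrey}
\Big(\osc_{B(x,r)}Y_f\Big)^n\le\int_{\R^n}\frac{F(y)^n\,dy}{(1+|x-y|/r)^{n+1}}.
\end{equation}
Consequently $Y_f$ is differentiable almost everywhere and maps null sets to null sets.
\end{itemize}
\end{thm}

Theorems \ref{berg} and \ref{div} come from one general result. Let $V,W$ be finite-dimensional complex Hilbert spaces and let $n\ge1$. Let $A\colon\R^n\setminus\{0\}\to\mathrm{Lin}(V,W)$ be smooth, positively homogeneous, of locally constant rank and not identically zero. We assume the cancellation condition
\begin{equation}\label{C}
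\operatorname{span}\bigcup_{\xi\ne0}\ker A(\xi)=V.
\end{equation}
For differential operators it says that $A^*$ is canceling in the sense of Van Schaftingen \cite{VS}. It is necessary for what follows (Remark \ref{nec}). It holds in the following examples:
\begin{itemize}
\item the exterior derivative on $l$-forms, $1\le l\le n-1$, and in particular the divergence;
\item the Fefferman-Stein map $(f_0,\dots,f_n)\mapsto f_0+\sum_j\mathcal R_jf_j$, where the $\mathcal R_j$ are the Riesz transforms;
\item the projection onto positive frequencies on $\R$.
\end{itemize}
Fix $1<p<\infty$ and $1\le q\le\infty$, and let $X:=\dot F^{n/p}_{p,q}(\R^n,V)$. For $q=2$ this is the critical Sobolev (Riesz potential) space.

Our formula uses the Littlewood-Paley pieces $v_j$ of $v\in X$, a square function $Gv$ with $\|Gv\|_{L^p}=\|v\|_X$, and a fixed matrix-valued Schwartz function $\Phi$ with $A(D)\Phi=0$ and $\Phi(0)=\mathrm{Id}$. They are defined in Section \ref{prel}. We set $S0=0$ and, with $d\mu=(Gv)^p\,dx$,
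\begin{equation}\label{formula}
Sv(x):=\sum_{j\in\Z}\Big(v_j(x)-\int\Phi\big(2^j(x-y)\big)v_j(y)\frac{d\mu(y)}{\mu_j(y)}\Big),\qquad
\mu_j(y):=\int\frac{d\mu(z)}{(1+2^j|y-z|)^{n+1}}.
\end{equation}
The main result of the paper is the following.

\begin{thm}\label{main}
The series \eqref{formula} converges absolutely and uniformly, and $S$ maps $X$ to $X\cap C_0$. Moreover, for all $v,\tv\in X$:
\begin{itemize}
\item[(i)] $A(D)Sv=A(D)v$ and $\|Sv\|_{L^\infty}+\|Sv\|_X\le C\|v\|_X$.
\item[(ii)] $\|Sv\|_Z\le C_Z\|v\|_Z$ for every $Z=\dot B^s_{a,b}$ or $\dot F^s_{a,b}$ with $s\in\R$ and $1\le a,b\le\infty$ ($a<\infty$ in the second case).
\item[(iii)] $\|Sv-S\tv\|_X\le C\|v-\tv\|_X$ and $\|Sv-S\tv\|_{L^\infty}\le C\omega_p\big(\|v-\tv\|_X,\|v\|_X+\|\tv\|_X\big)$.
\end{itemize}
The last estimate is optimal:
\begin{itemize}
\item[(iv)] There are $c,t_0>0$ such that every map $R$ from the unit ball of $X$ to $L^\infty$ with $A(D)Rv=A(D)v$ satisfies $\md_R(t)\ge c\,t(\log1/t)^{1-1/p}$ for $0<t<t_0$.
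\end{itemize}
\end{thm}

For a fixed measure $\mu$, the right-hand side of \eqref{formula} is linear in $v$. This gives the exact price of linearity on finite-dimensional spaces of data.

\begin{cor}\label{fin}
On every subspace $X_0\subset X$ of dimension at most $M$, $M\ge2$, there is a linear map $L$ with
\[
A(D)Lv=A(D)v,\qquad\|Lv\|_X\le C\|v\|_X,\qquad\|Lv\|_{L^\infty}\le C(\log M)^{1-1/p}\|v\|_X .
\]
The order of growth in $M$ cannot be improved.
\end{cor}

Let us comment on earlier work, which is concerned with existence, that is, with part (i) of Theorem \ref{main}. Bourgain and Brezis \cite{BB03,BB07} treated $\dot W^{1,n}$ by iterating a nonlinear approximation lemma. Their method was extended in \cite{BMR,BRWY} to Hodge systems in $\dot F^{n/p}_{p,q}$ with $p>n-l$. Recently this restriction was overcome by duality. Ars\'enio \cite{A1,A2} obtained a range of spaces that includes $1<p\le q\le2$, and Dai, Deng, Shi, Wu and Yang \cite{Dai} obtained $q=2$ for all $p$. For the Fefferman-Stein map on the torus with $p=q=2$, existence is proved in \cite{DRW}. On the circle it also follows from the theorem of Peller and Khrushchev \cite{PK} that best analytic approximation preserves Besov regularity.

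Constructions of bounded solutions of $\dv Y=f$ were given by Tadmor \cite{T}, through a hierarchy of minimisation problems, and by Cohen, DeVore and Tadmor \cite{CDT}, whose explicit formulas address the $L^\infty$ bound alone. The Bartle-Graves theorem \cite{BG} turns any of these existence results into a continuous selection, but supplies no modulus. See \cite{Aj} for homogeneous right inverses from the viewpoint of Banach space geometry. To our knowledge, formula \eqref{formula}, parts (iii) and (iv) of Theorem \ref{main}, and Theorem \ref{div}(iii) are new. The proof of part (i) uses none of the existence results above.

Several ideas in the proofs have predecessors. Solution kernels that depend on the datum go back to Jones \cite{J}, and scale-by-scale corrections to Uchiyama \cite{U}. Cancelling the contribution of a point mass exactly and summing the errors by telescoping is the mechanism of Stolyarov's proof of Maz'ya's $\Phi$-inequalities \cite{St}. It is used on the dual side in \cite{A2,Dai}; here it is applied pointwise to the solution. The logarithm arises as in the Brezis-Wainger inequality \cite{BW}. The lower bound uses a discrete form of linearisation by averaging, as in \cite{L,Be}.

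Section \ref{prel} fixes the notation. Section \ref{sel} proves parts (i) and (ii) of Theorem \ref{main}, Section \ref{stab} proves part (iii), and Section \ref{opt} proves part (iv) and Corollary \ref{fin}. Section \ref{secdiv} treats the divergence equation. Section \ref{secberg} returns to Bergman spaces. The Appendix derives the pointwise consequences of \eqref{morrey}.

\section{Preliminaries}\label{prel}

We write $p'=p/(p-1)$. The constants in $\ls$ depend on $n$, $A$, the function spaces and the domain. They never depend on the functions, the measures, the point or the scale. We put
\[
m:=n+1,\qquad k_j(x):=(1+2^j|x|)^{-m}.
\]

\subsection{Function spaces}

Homogeneous spaces are taken in the space of tempered distributions modulo polynomials, on which $A(D)$ acts continuously. Fix a real radial $\varphi\in C_c^\infty$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_j\varphi(2^{-j}\xi)=1$ for $\xi\ne0$. Let $v_j:=\varphi(2^{-j}D)v$. For $Z$ as in Theorem \ref{main}(ii), the norm is $\|v\|_Z=\|(v_j)\|_z$. Here $\|(u_j)\|_z$ is the norm of $(2^{js}u_j)$ in $L^a(\ell^b)$ for $\dot F^s_{a,b}$, and in $\ell^b(L^a)$ for $\dot B^s_{a,b}$.

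Suppose that each $u_j$ has spectrum in $\Gamma_j:=\{2^{j-1}\le|\xi|\le2^{j+1}\}$, and let
\[
u_j^*(x):=\sup_y k_j(x-y)|u_j(y)|
\]
be its Peetre maximal function. Since $m>n$, we have the standard estimates
\begin{equation}\label{peetre}
|\nabla u_j|\ls2^ju_j^*,\qquad\|(u_j^*)\|_z\ls\|(u_j)\|_z,\qquad\Big\|\sum_ju_j\Big\|_Z\ls\|(u_j)\|_z ,
\end{equation}
see \cite[Chapters 1, 2 and 5]{Tr}. We may therefore define
\[
Gv(x):=\big\|\big(2^{jn/p}v_j^*(x)\big)_j\big\|_{\ell^q}
\]
and use $\|v\|_X:=\|Gv\|_{L^p}$ as the norm of $X$. Note that $|Gv-G\tv|\le G(v-\tv)$ almost everywhere, and that $Gv>0$ everywhere if $v\neq0$.

For a finite positive measure $\mu$ with total mass $\|\mu\|$, we write $\mu_j:=k_j*\mu$, as in \eqref{formula}. Since $k_j(x-z)\ge k_j(x-y)k_j(y-z)$, both $F=v_j^*$ and $F=\mu_j$ vary slowly:
\begin{equation}\label{slow}
F(y)\le(1+2^j|x-y|)^mF(x)\qquad\text{for all }x,y.
\end{equation}

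\begin{lem}\label{rearr}
Let $B_j$ be any balls of radii $2^{-j}$, and suppose $0\le b_j\le2^{-jn/p}F$ almost everywhere on $B_j$. Then $\sum_jb_j^p\ls\|F\|_{L^p}^p$. In particular,
\begin{equation}\label{jaw}
\sum_j\|v_j^*\|_{L^\infty}^p\ls\|v\|_X^p .
\end{equation}
\end{lem}

\begin{proof}
The decreasing rearrangement of $F$ is at least $2^{jn/p}b_j$ on the interval $(|B_{j+1}|,|B_j|)$. These intervals are disjoint and have lengths comparable to $2^{-jn}$, which proves the first assertion. By \eqref{slow}, it applies to $F=Gv$ and $b_j=2^{-m}v_j^*(x_j)$ for arbitrary points $x_j$. This gives \eqref{jaw}.
\end{proof}

\subsection{Local masses of a measure}

Let $\mu\ne0$. Then $0<\mu_j\le\mu_{j-1}\le2^m\mu_j$ and $\mu_j\le\|\mu\|$. The quantity
\[
d_j^\mu(x):=\frac{\mu_{j-1}(x)-\mu_j(x)}{\mu_j(x)}\in[0,2^m]
\]
is small when $\mu$, seen from $x$ at scale $2^{-j}$, is close to a point mass at $x$.

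\begin{lem}\label{mass}
For all $x\in\R^n$ and $\lambda>0$,
\begin{align}
\int\min(1,2^j|x-y|)\,k_j(x-y)\,d\mu(y)&\le3\big(\mu_{j-1}(x)-\mu_j(x)\big),\label{moment}\\
\sum_{j:\ \mu_j(x)\le\lambda^p}\mu_j(x)^{1/p}d_j^\mu(x)&\ls\lambda,\label{small}\\
\sum_{j:\ \mu_j(x)>\lambda^p}d_j^\mu(x)&\ls\log_+\big(\|\mu\|/\lambda^p\big).\label{large}
\end{align}
If $(Gv)^p\,dx\le\mu$, then also
\begin{equation}\label{dom}
v_j^*(x)\ls\mu_j(x)^{1/p}.
\end{equation}
\end{lem}

\begin{proof}
With $\rho=2^j|x-y|$, we have
\[
\frac{k_{j-1}(x-y)}{k_j(x-y)}-1\ge\frac{1+\rho}{1+\rho/2}-1=\frac{\rho}{2+\rho}\ge\frac{\min(1,\rho)}3,
\]
which gives \eqref{moment}. On $[0,2^m]$ we have $d\ls(1+d)^{1/p}-1$ and $d\ls\log(1+d)$. Hence
\[
\mu_j^{1/p}d_j^\mu\ls\mu_{j-1}^{1/p}-\mu_j^{1/p},\qquad d_j^\mu\ls\log\mu_{j-1}-\log\mu_j .
\]
The index sets in \eqref{small} and \eqref{large} are intervals of $\Z$, so both sums telescope. In the first one we use $\mu_{j-1}\le2^m\lambda^p$. Finally, \eqref{slow} gives $Gv\ge2^{-m}2^{jn/p}v_j^*(x)$ on $B(x,2^{-j})$. Integrating the $p$-th power over this ball gives \eqref{dom}.
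\end{proof}

\subsection{The kernel $\Phi$}

Let $\Pi(\xi)$ be the orthogonal projection onto $\ker A(\xi)$. It is homogeneous of degree zero, and it is smooth because the rank is locally constant. By \eqref{C}, the matrix $\Pi_0:=(2\pi)^{-n}\int\varphi^2\,\Pi\,d\xi$ is positive definite. We define
\[
\widehat\Phi:=\varphi^2\,\Pi\,\Pi_0^{-1},\qquad\Phi_j(x):=\Phi(2^jx).
\]
Then $\Phi$ is a Schwartz function, $\Phi(0)=\mathrm{Id}$, the spectrum of $\Phi_j$ lies in $\Gamma_j$, and $A(D)\Phi_j=0$. If $A(-\xi)=\overline{A(\xi)}$, as for the divergence, then $\Phi$ is real and $S$ preserves real-valued functions.

\begin{Rem}\label{nec}
If \eqref{C} fails, some $a\ne0$ is orthogonal to every $\ker A(\xi)$. Then $a=A(\xi)^*b(\xi)$ with $b$ smooth and homogeneous. Thus $A(D)u=A(D)v$ forces $\langle u,a\rangle=\langle v,a\rangle$ modulo polynomials. Since $X\not\subset L^\infty$, bounded solutions do not exist in general.
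\end{Rem}

\section{An explicit Bourgain-Brezis selection}\label{sel}

For a finite positive measure $\mu\ne0$ and $v\in X$, we consider the linear expressions
\[
T_j^\mu v(x):=v_j(x)-\int\Phi_j(x-y)v_j(y)\frac{d\mu(y)}{\mu_j(y)} .
\]
By \eqref{slow} and \eqref{jaw}, the measure $v_j\mu/\mu_j$ has uniformly bounded variation on balls of radius $2^{-j}$. Hence the integral converges, $T_j^\mu v$ has spectrum in $\Gamma_j$, and
\begin{equation}\label{constraint}
A(D)T_j^\mu v=A(D)v_j .
\end{equation}
If $\mu$ is a point mass at $x$, then $T_j^\mu v(x)=0$. The following proposition makes this quantitative.

\begin{prop}\label{key}
We have
\begin{equation}\label{point}
|T_j^\mu v|\ls v_j^*\,d_j^\mu\ls v_j^* .
\end{equation}
If $(Gv)^p\,dx\le\mu$, then $T^\mu v:=\sum_jT_j^\mu v$ converges absolutely and uniformly to a function in $C_0$, and for every $\lambda>0$
\begin{equation}\label{BWtype}
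\sum_j|T_j^\mu v|\ls\lambda+\|v\|_X\big[\log_+(\|\mu\|/\lambda^p)\big]^{1/p'}.
\end{equation}
\end{prop}

\begin{proof}
{\bf 1.} Fix $x$ and $j$, and write $\rho=2^j|x-y|$. Set
\begin{equation}\label{defpi}
d\pi(y):=\frac{k_j(x-y)\,d\mu(y)}{\mu_j(x)},\qquad r(y):=\frac{\mu_j(x)}{\mu_j(y)},\qquad\Psi(y):=\frac{\Phi_j(x-y)}{k_j(x-y)} .
\end{equation}
Since $\pi$ is a probability measure,
\begin{equation}\label{defK}
T_j^\mu v(x)=\int K\,d\pi,\qquad K(y):=v_j(x)-r(y)\Psi(y)v_j(y).
\end{equation}
We claim that
\begin{equation}\label{Kbound}
|K(y)|\ls v_j^*(x)\min(1,\rho).
\end{equation}
Indeed, $r(y)\le(1+\rho)^m$ and $|v_j(y)|\le(1+\rho)^mv_j^*(x)$, while $\Psi$ decays faster than any power of $\rho$. This settles the case $\rho\ge1$. For $\rho\le1$, we have $|r(y)-1|\ls\rho$ by \eqref{slow}, and $|\Psi(y)-\mathrm{Id}|\ls\rho$ because $\Phi(0)=\mathrm{Id}$. We also have $|v_j(y)-v_j(x)|\ls\rho\,v_j^*(x)$ by \eqref{peetre} and \eqref{slow}. This proves \eqref{Kbound}, and \eqref{point} follows from \eqref{moment}.

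{\bf 2.} Let $(Gv)^p\,dx\le\mu$ and $J\subset\Z$. For the indices with $\mu_j(x)\le\lambda^p$, we use \eqref{dom} and \eqref{small}. For the others, we use H\"older's inequality, the bound $(d_j^\mu)^{p'}\ls d_j^\mu$ and \eqref{large}. We obtain
\[
\sum_{j\in J}|T_j^\mu v(x)|\ls\lambda+\Big(\sum_{j\in J}\|v_j^*\|_{L^\infty}^p\Big)^{1/p}\big[\log_+(\|\mu\|/\lambda^p)\big]^{1/p'}.
\]
By \eqref{jaw}, the choice $J=\Z$ gives \eqref{BWtype}. Taking $J=\{|j|>N\}$ and letting first $N\to\infty$ and then $\lambda\to0$ gives uniform convergence. Each $T_j^\mu v$ is a band-limited function in $L^p$, hence belongs to $C_0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(i) and (ii).}
We have $Sv=T^\mu v$ with $d\mu=(Gv)^p\,dx$, so $\|\mu\|=\|v\|_X^p$. Proposition \ref{key} with $\lambda=\|v\|_X$ gives the convergence and the $L^\infty$ bound. Summing \eqref{constraint} gives $A(D)Sv=A(D)v$. By \eqref{point} and \eqref{peetre},
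\[
\|Sv\|_Z\ls\|(v_j^*)\|_z\ls\|v\|_Z ,
\]
and this includes the case $Z=X$.\hfill$\Box$

\section{Dependence on the datum}\label{stab}

\subsection{Changing the measure}

\begin{lem}\label{change}
Let $\mu,\tm$ be nonzero finite positive measures and let $\delta:=|\mu-\tm|$. For every $v\in X$,
\[
|T_j^\mu v-T_j^{\tm}v|\ls\frac{v_j^*}{\mu_j}\Big(\delta_{j-1}-\delta_j+\delta_j\,d_j^{\tm}\Big).
\]
\end{lem}

\begin{proof}
Fix $x$ and $j$. We use the notation \eqref{defpi}, \eqref{defK}, with tildes for the objects built from $\tm$. The functions $v_j^*$, $\mu_j$, $\tm_j$, $\delta_j$ are evaluated at $x$. The difference to be estimated is
\begin{equation}\label{split}
\int K\,d(\pi-\tilde\pi)+\int(K-\tilde K)\,d\tilde\pi .
\end{equation}
From the identity $\mu_j(\pi-\tilde\pi)=k_j(x-\cdot)(\mu-\tm)+(\tm_j-\mu_j)\tilde\pi$, we get
\begin{equation}\label{tv}
|\pi-\tilde\pi|\le\frac{k_j(x-\cdot)\,\delta+\delta_j\tilde\pi}{\mu_j},\qquad\|\pi-\tilde\pi\|\le\frac{2\delta_j}{\mu_j}.
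\end{equation}
The required bound for the first integral in \eqref{split} follows from \eqref{tv}, \eqref{Kbound} and \eqref{moment}, the last one applied to $\delta$ and to $\tm$.

For the second integral, since $\pi$ and $\tilde\pi$ both have mass one,
\[
\frac1{r(y)}-\frac1{\tilde r(y)}=\int\Big(\frac{k_j(y-z)}{k_j(x-z)}-1\Big)\,d(\pi-\tilde\pi)(z).
\]
The integrand is at most $(1+\rho)^m-1\ls\min(1,\rho)(1+\rho)^m$ in absolute value. As $r,\tilde r\le(1+\rho)^m$, we deduce from \eqref{tv} that
\[
|r(y)-\tilde r(y)|\ls\min(1,\rho)(1+\rho)^{3m}\,\delta_j/\mu_j .
\]
The decay of $\Psi$ now gives $|K-\tilde K|\ls v_j^*\min(1,\rho)\,\delta_j/\mu_j$. We integrate against $\tilde\pi$ and use \eqref{moment}.
\end{proof}

\subsection{Proof of Theorem \ref{main}(iii)}

By part (i), we may assume that $v$ and $\tv$ are nonzero and distinct. We put
\[
g:=G(v-\tv),\qquad H:=Gv+G\tv,\qquad t:=\|g\|_{L^p},\qquad\Lambda:=\|v\|_X+\|\tv\|_X .
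\]
Let $\mu,\tm,\sigma,\gamma$ be the measures with densities $(Gv)^p$, $(G\tv)^p$, $H^p$, $g^p$ respectively. Then $\sigma$ is comparable to $\mu+\tm$, we have $\|\sigma\|\le\Lambda^p$, and
\begin{equation}\label{delta}
\delta:=|\mu-\tm|\le pH^{p-1}g\,dx=p\,h\,\sigma,\qquad h:=g/H .
\end{equation}
We write $Sv-S\tv=\sum_jU_j$, where
\[
U_j:=T_j^\mu v-T_j^{\tm}\tv=T_j^\mu(v-\tv)+E_j,\qquad E_j:=T_j^\mu\tv-T_j^{\tm}\tv .
\]

\noindent{\bf Claim 1.} $\|Sv-S\tv\|_X\ls t$.

\smallskip\noindent{\bf Proof of Claim 1.}
Let $M_\sigma$ be the centred maximal operator with respect to $\sigma$. By the Besicovitch covering theorem, it is bounded on $L^p(\sigma)$ with a norm depending only on $n$ and $p$ \cite[Theorem 2.19]{Mat}. Therefore
\begin{equation}\label{max}
\|H\,M_\sigma h\|_{L^p}=\|M_\sigma h\|_{L^p(\sigma)}\ls\|h\|_{L^p(\sigma)}=t .
\end{equation}
The kernel $k_j$ is a positive superposition of indicator functions of balls centred at the origin. Hence \eqref{delta} yields
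\begin{equation}\label{ratio}
\delta_j/\sigma_j\le p\,M_\sigma h .
\end{equation}
Lemma \ref{change} gives $|E_j|\ls\tv_j^*\delta_j/\mu_j$. Exchanging the two measures, it also gives $|E_j|\ls\tv_j^*\delta_j/\tm_j$. Thus $|E_j|\ls\tv_j^*\delta_j/\sigma_j$, and by \eqref{point} and \eqref{ratio}
\[
\big\|(2^{jn/p}U_j)_j\big\|_{\ell^q}\ls g+H\,M_\sigma h .
\]
The claim follows from \eqref{peetre} and \eqref{max}.

\medskip\noindent{\bf Claim 2.} For every $x$, we have $\sum_j|U_j(x)|\ls t\,\mathcal L^{1/p'}$, where $\mathcal L:=\log(e+\Lambda/t)$.

\smallskip\noindent{\bf Proof of Claim 2.}
All quantities are evaluated at $x$. Minkowski's inequality for the measure $k_j(x-y)\,dy$ gives
\[
|\mu_j^{1/p}-\tm_j^{1/p}|\le\gamma_j^{1/p}\le t .
\]
Let $J:=\{j:\mu_j>(2t)^p\}$. For $j\notin J$, both $\mu_j$ and $\tm_j$ are at most $(3t)^p$. By \eqref{point}, \eqref{dom} and \eqref{small},
\[
\sum_{j\notin J}|U_j|\le\sum_{j\notin J}\big(|T_j^\mu v|+|T_j^{\tm}\tv|\big)\ls t .
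\]
For $j\in J$, the numbers $\mu_j,\tm_j,\sigma_j$ are comparable and exceed $t^p$. So \eqref{large} gives
\begin{equation}\label{threelogs}
\sum_{j\in J}\big(d_j^\mu+d_j^{\tm}+d_j^\sigma\big)\ls\mathcal L .
\end{equation}
By \eqref{point}, Lemma \ref{change} and the bound $\tv_j^*\ls\sigma_j^{1/p}$, we have for $j\in J$
\begin{equation}\label{three}
|U_j|\ls(v-\tv)_j^*\,d_j^\mu+b_j\,d_j^{\tm}+\sigma_j^{-1/p'}(\delta_{j-1}-\delta_j),\qquad b_j:=\tv_j^*\,\frac{\delta_j}{\sigma_j}.
\end{equation}
We show that each of these three terms is the product of a sequence of $\ell^p$-norm $\ls t$ and a sequence of $\ell^{p'}(J)$-norm $\ls\mathcal L^{1/p'}$.

For the first term, this follows from \eqref{jaw} and \eqref{threelogs}, since $d_j^\mu$ is bounded.

For the second term, \eqref{slow} and \eqref{ratio} give $b_j\ls2^{-jn/p}H(y)M_\sigma h(y)$ for $y\in B(x,2^{-j})$. Lemma \ref{rearr} and \eqref{max} then give $\sum_jb_j^p\ls t^p$, and we use \eqref{threelogs} again.

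For the third term, we apply H\"older's inequality to \eqref{delta} with the nonnegative kernel $k_{j-1}-k_j$:
\[
\sigma_j^{-1/p'}(\delta_{j-1}-\delta_j)\le p\,(\gamma_{j-1}-\gamma_j)^{1/p}\,(d_j^\sigma)^{1/p'} .
\]
Here $\sum_j(\gamma_{j-1}-\gamma_j)\le\|\gamma\|=t^p$, and \eqref{threelogs} controls the second factor.

Summing \eqref{three} over $J$ by H\"older's inequality proves Claim 2, and with it part (iii).\hfill$\Box$

\section{Optimality of the modulus}\label{opt}

Let $\mathcal D_j$, $j\ge1$, be the set of dyadic cubes $Q=x_Q+[0,2^{-j})^n$ contained in $[0,1)^n$. For a Schwartz function $\theta$ and $Q\in\mathcal D_j$, let $\theta_Q(x):=\theta(2^j(x-x_Q))$. We call a finite set $I$ of cubes \emph{thin} if it contains at most one cube of each size. For thin $I$,
\begin{equation}\label{thin}
\Big\|\sum_{Q\in I}|Q|^{-1/p}|\theta_Q|\Big\|_{L^p}\le C_\theta(\#I)^{1/p}.
\end{equation}
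To see this, let $B_j$ be finitely many balls of radii $2^{l-j}$, with distinct $j$. A geometric sum is controlled by its largest term, so $(\sum_j2^{jn/p}1_{B_j})^p\ls\sum_j2^{jn}1_{B_j}$. Thus \eqref{thin} holds for $1_{B(0,2^l)}$ in place of $\theta$, with constant $C2^{ln/p}$. It remains to use $|\theta|\le C_\theta\sum_{l\ge0}2^{-lm}1_{B(0,2^l)}$.

\begin{prop}\label{lower}
Let $\theta$ be a $V$-valued Schwartz function. Let $e_Q$ be vectors in a normed space such that $\|\sum_{Q\in I}e_Q\|\le C_0(\#I)^{1/p}$ for all thin $I$. Let $R$ map the unit ball of this space to $L^\infty(\R^n,V)$, and suppose that
\begin{equation}\label{test}
\int\big\langle R(v+\tau e_Q)-Rv,\ \theta_Q\big\rangle\,dx=\tau|Q|
\end{equation}
whenever $\tau>0$ and both points lie in the ball. Then $\md_R(t)\ge c\,t(\log1/t)^{1/p'}$ for $0<t<t_0$, where $c$ and $t_0$ do not depend on $R$.
\end{prop}

\begin{proof}
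Let $t$ be small. We may assume $\varepsilon:=\md_R(t)<\infty$. We put
\[
N:=\Big\lfloor\frac{\log_2(1/t)}{2n}\Big\rfloor,\qquad\mathcal D:=\bigcup_{j=1}^N\mathcal D_j,\qquad\tau:=\frac{t}{C_0N^{1/p}} .
\]
Then $\#\mathcal D\le2t^{-1/2}$. For $z\in\{1,\dots,N^2+1\}^{\mathcal D}$, the vector $v(z):=\tau\sum_Qz_Qe_Q$ has norm at most $2(N^2+1)t^{1/2}$, which is less than $1$ for small $t$. Write $\mathbf 1_I\in\{0,1\}^{\mathcal D}$ for the indicator of $I\subset\mathcal D$, and set
\[
D_Q(z):=Rv(z+\mathbf 1_{\{Q\}})-Rv(z),\qquad L_Q:=\mathbb E\,D_Q(z).
\]
Here $\mathbb E$ is the average over $z\in\{1,\dots,N^2\}^{\mathcal D}$. This is a finite average, so no measurability of $R$ is needed. Note that $\|D_Q(z)\|_{L^\infty}\le\varepsilon$ whenever $D_Q(z)$ is defined.

\smallskip\noindent{\bf Claim.} For every thin $I\subset\mathcal D$, we have $\|\sum_{Q\in I}L_Q\|_{L^\infty}\le3\varepsilon$.

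\smallskip\noindent{\bf Proof of the claim.}
Write $I=\{Q_1,\dots,Q_l\}$ with $l\le N$, and let $I_i:=\{Q_1,\dots,Q_{i-1}\}$. Then
\[
\sum_{i=1}^lD_{Q_i}(z+\mathbf 1_{I_i})=Rv(z+\mathbf 1_I)-Rv(z).
\]
The right-hand side has norm at most $\varepsilon$, because $\|\tau\sum_{Q\in I}e_Q\|\le t$. The symmetric difference of the box $\{1,\dots,N^2\}^{\mathcal D}$ and its translate by $\mathbf 1_{I_i}$ has relative size at most $2N/N^2$. Hence
\[
\|\mathbb E\,D_{Q_i}(z+\mathbf 1_{I_i})-L_{Q_i}\|_{L^\infty}\le2\varepsilon/N .
\]
Summing over $i$ proves the claim.

\smallskip
Subsets of thin sets are thin. We may therefore sort the vectors $L_Q(x)$ by the sign of each real coordinate, and conclude that $\sum_{Q\in I}|L_Q(x)|\ls\varepsilon$ for almost every $x$ and all thin $I\subset\mathcal D$. In other words,
\[
\sum_{j=1}^N\max_{Q\in\mathcal D_j}|L_Q(x)|\ls\varepsilon\qquad\text{for almost every }x.
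\]
Since $\theta$ is a Schwartz function, $\sum_{Q\in\mathcal D_j}|\theta_Q(x)|\le C_\theta(1+|x|)^{-m}$ uniformly in $j\ge1$. Averaging \eqref{test} and summing over $Q$, we find
\[
N\tau=\sum_{Q\in\mathcal D}\tau|Q|=\sum_{Q\in\mathcal D}\int\langle L_Q,\theta_Q\rangle\,dx\le C_\theta'\,\varepsilon .
\]
As $N\tau=tN^{1/p'}/C_0$, the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(iv).}
Since $A\not\equiv0$, there is a Schwartz function $\eta$ with spectrum in $\Gamma_0$ such that $\theta:=A(D)^*\eta$ has $\|\theta\|_{L^2}=1$. We take $e_Q:=\theta_Q$. The bound on thin sums in $X$ follows from \eqref{peetre} and \eqref{thin}. By homogeneity, $\theta_Q$ is a multiple of $A(D)^*\eta_Q$. It is therefore orthogonal to $R(v+\tau e_Q)-Rv-\tau\theta_Q$, which $A(D)$ annihilates. Since $\|\theta_Q\|_{L^2}^2=|Q|$, this is \eqref{test}, and Proposition \ref{lower} applies.\hfill$\Box$

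\medskip\noindent{\bf Proof of Corollary \ref{fin}.}
Let $(v^i)$ be an Auerbach basis of $X_0$. Thus $\|v^i\|_X=1$, and every $v$ in the unit ball of $X_0$ has coordinates of modulus at most $1$. For such $v$ we have $Gv\le F:=\sum_iGv^i$. Take $d\mu=F^p\,dx$ and $L=T^\mu$. Then $\|\mu\|\le M^p$, and the estimates follow from \eqref{point}, \eqref{peetre} and \eqref{BWtype} with $\lambda=1$.

Conversely, the proof of part (iv) uses $R$ only on the span of at most $2t^{-1/2}$ vectors. If $R=L$ is linear on this span, then $\md_L(t)\le t\|L\|_{X\to L^\infty}$. Taking $t=4/M^2$ gives $\|L\|_{X\to L^\infty}\ge c(\log M)^{1/p'}$ for large $M$.\hfill$\Box$

\section{The divergence equation}\label{secdiv}

\noindent{\bf Proof of Theorem \ref{div}.} We take $A(D)=\dv$, $p=n$ and $q=2$, so that $X=\dot W^{1,n}$.

\medskip\noindent{\bf 1. Part (i) on $\R^n$.}
The field $v:=\nabla\Delta^{-1}f$ depends linearly on $f$, and $\|v\|_X\ls\|f\|_{L^n}$. We set $Y_f:=Sv$. By \eqref{constraint}, the divergence of the $j$-th term of the series is $f_j$. Since $\sum_jf_j=f$ in $L^n$, we get $\dv Y_f=f$ as distributions. The bounds in $X$ from Sections \ref{sel} and \ref{stab} also hold for the partial sums, and by the Littlewood-Paley theorem they control the gradients of those sums in $L^n$. Passing to the limit gives \eqref{div1}. Estimate \eqref{div2} is contained in Theorem \ref{main}(iii).

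\medskip\noindent{\bf 2. Part (iii).}
Write $Y=Y_f$ and $d\mu=(Gv)^n\,dx$. It suffices to prove \eqref{morrey} for $r=2^{-l}$. By \eqref{point}, \eqref{dom} and \eqref{small}, the tail $Y^l:=\sum_{j\ge l}T_j^\mu v$ satisfies $|Y^l|\ls\mu_l^{1/n}$ everywhere. Let $\psi$ be a Schwartz function with $\widehat\psi=1$ on the unit ball, and let $\psi^l:=2^{ln}\psi(2^l\cdot)$. Convolution with $\psi^l$ leaves the terms with $j<l$ unchanged. Hence, for $y\in B(x,r)$, \eqref{slow} gives
\[
|Y-\psi^l*Y|(y)=|Y^l-\psi^l*Y^l|(y)\ls\mu_l(x)^{1/n}.
\]
For the same $y$, H\"older's inequality gives
\[
r\,|\psi^l*\nabla Y|(y)\ls\Big(\int k_l(x-z)|\nabla Y(z)|^n\,dz\Big)^{1/n}.
\]
These two estimates prove \eqref{morrey} with $F=C(Gv+|\nabla Y|)$. The remaining assertions of (iii) are proved in the Appendix.

\medskip\noindent{\bf 3. Part (i) on a John domain.}
We first localise. Let $W$ be the open unit cube, let $\kappa>1$, and let $\chi\in C_c^\infty(\kappa W)$ be equal to $1$ on $W$. Bogovskii's operator $\mathcal B$ \cite{Bog} is a bounded linear right inverse of the divergence, from the mean-zero functions in $L^{2n}(\kappa W)$ to $W^{1,2n}_0(\kappa W)\subset C_0(\kappa W)$. Given $f\in L^n_*(W)$, extended by zero, let $Y$ be the field of Step 1 minus its mean over $\kappa W$. The function $\nabla\chi\cdot Y=\dv(\chi Y)-f$ has mean zero, so we may define
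\[
Z_W(f):=\chi Y-\mathcal B(\nabla\chi\cdot Y)\in C_0\cap W_0^{1,n}(\kappa W).
\]
Then $\dv Z_W(f)=f$. By the Sobolev-Poincar\'e inequality, $Y\mapsto\nabla\chi\cdot Y$ is bounded from the mean-zero fields in $W^{1,n}(\kappa W)$, normed by $\|\nabla Y\|_{L^n}$, to $L^{2n}$. Hence $Z_W$ satisfies \eqref{div1} and \eqref{div2}. These estimates are scale invariant, so we obtain such a map on every cube, with the same constants.

We now use the decomposition theorem of Diening, R\r{u}\v{z}i\v{c}ka and Schumacher \cite[Sections 3 and 4]{DRS}. For a bounded John domain $\Omega$, it provides $\kappa>1$, cubes $W_i$ whose dilates $\kappa W_i$ lie in $\Omega$ and have bounded overlap, and linear maps $P_i\colon L^n_*(\Omega)\to L^n_*(W_i)$ such that
\[
f=\sum_iP_if,\qquad\sum_i\|P_if\|_{L^n}^n\ls\|f\|_{L^n}^n .
\]
We set $Y_f:=\sum_iZ_{W_i}(P_if)$. By bounded overlap, the series converges in $W_0^{1,n}(\Omega)$ and \eqref{div1} holds. It converges uniformly because $\|P_if\|_{L^n}\to0$. Finally,
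\[
\|Y_f-Y_g\|_{L^\infty}\ls\sup_i\ \omega_n\big(\|P_i(f-g)\|_{L^n},\|P_if\|_{L^n}+\|P_ig\|_{L^n}\big).
\]
Since $\omega_n$ is increasing and homogeneous, this gives \eqref{div2}.

\medskip\noindent{\bf 4. Part (ii).}
After a translation and a dilation, we may assume $[-1,2]^n\subset\Omega$. Choose a real $\eta\in C_c^\infty(B(0,1))$ such that $\theta:=\nabla\eta$ has $\|\theta\|_{L^2}=1$. Let $e_Q:=\dv\theta_Q\in L^n_*(\Omega)$. The bound on thin sums is \eqref{thin}, applied to $\Delta\eta$ with $p=n$. The field $R(f+\tau e_Q)-Rf-\tau\theta_Q$ is divergence-free in $\Omega$, so it is orthogonal to the gradient $\theta_Q$. Thus \eqref{test} holds for $Rf$ extended by zero, and Proposition \ref{lower} concludes the proof.\hfill$\Box$

\section{Consequences for Bergman spaces}\label{secberg}

\noindent{\bf Proof of Theorem \ref{berg}.}
The square of the $\dot H^{1/2}$-seminorm is a multiple of the Dirichlet integral of the harmonic extension. Hence the Cayley transform identifies $\dot H^{1/2}(S^1)$ with $\dot H^{1/2}(\R)$, modulo constants. It preserves the splitting into holomorphic and antiholomorphic parts, and it sends $C_0(\R)$ isometrically into $C^0(S^1)$.

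Take $n=1$, $p=q=2$, $V=\C$ and $A=1_{(0,\infty)}$. Then $A(D)$ is the projection onto the holomorphic part of $X$. Let $v_f\in X$ correspond to the trace of a primitive of $f$. The map $f\mapsto v_f$ is an isomorphism from $\mathcal A^2(\D)$ onto $A(D)X$, and \eqref{rep} means $A(D)u=v_f$. So $u_f:=Sv_f$ has the required properties, by Theorem \ref{main}.

Conversely, given $R$, we assign to $v\in X$ the function $Rf$, where $v_f=A(D)v$. After a fixed rescaling of the norms, Theorem \ref{main}(iv) applies to this map and gives the lower bound.\hfill$\Box$

\medskip
Pairing with $Sv$ also gives a version of \eqref{BBB} in every dimension. Let $r=(n+1)/n$ and $B:=\dot B^{-1/r}_{r,r}(\R^n)$. It is classical that the norm of $B$ is equivalent to the $L^r(\R^{n+1}_+)$-norm of the harmonic extension. The left-hand side below is therefore a Bergman norm of a system of conjugate harmonic functions.

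\begin{cor}
If $f=(f^0,\mathcal R_1f^0,\dots,\mathcal R_nf^0)$ belongs to $L^1+B$, then $\|f\|_B\le C\|f\|_{L^1+B}$.
\end{cor}

\begin{proof}
Take $p=q=n+1$, so that $B=X^*$, and let $A(D)$ be the adjoint of $f^0\mapsto f$. The kernels of $A(\xi)$ and $A(-\xi)$ are distinct hyperplanes, so \eqref{C} holds. Write $f=g+h$ with $g\in L^1$ and $h\in B$. Let $v$ be a Schwartz function with compact spectrum away from the origin, so that the series for $Sv$ is finite.

The operators $\Sigma_N:=\sum_{|j|\le N}\varphi(2^{-j}D)$ are uniformly bounded on $L^1$ and on $B$. The function $\Sigma_Nf=A(D)^*\Sigma_Nf^0$ belongs to $L^r$, and $Sv-v\in L^p$ is annihilated by $A(D)$. For large $N$ we therefore have
\[
|\langle f,v\rangle|=|\langle\Sigma_Nf,v\rangle|=|\langle\Sigma_Nf,Sv\rangle|\ls\|g\|_{L^1}\|Sv\|_{L^\infty}+\|h\|_B\|Sv\|_X\ls\big(\|g\|_{L^1}+\|h\|_B\big)\|v\|_X .
\]
Such functions $v$ are dense in $X$.
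\end{proof}

\section{Appendix}

Let $Y\colon\R^n\to\R^n$ satisfy \eqref{morrey} with $F\in L^n$. This is a variant, with tails, of the Rad\'o-Reichelderfer condition studied in \cite{Maly}. We check that the tails do no harm.

\medskip\noindent{\bf 1.}
The right-hand side of \eqref{morrey} is at most $Cr^nM(F^n)(x)$, where $M$ is the Hardy-Littlewood maximal operator. Since $F^n\in L^1$, it follows that $\limsup_{y\to x}|Y(y)-Y(x)|/|y-x|$ is finite for almost every $x$. By Stepanov's theorem, $Y$ is differentiable almost everywhere.

\medskip\noindent{\bf 2.}
Let $d\nu=(1+F^n)\,dx$ and fix $x$. The function $a(r):=r^{-n-1/2}\nu(B(x,r))$ is continuous, tends to $\infty$ as $r\to0$, and tends to $0$ as $r\to\infty$. Maximising it over $[\epsilon,\infty)$ and letting $\epsilon\to0$, we find arbitrarily small $r$ such that $a(r')\le a(r)$ for all $r'\ge r$. For these radii, \eqref{morrey} gives
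\[
|Y(B(x,r))|\ls\sum_{i\ge0}2^{-i(n+1)}\nu\big(B(x,2^ir)\big)\le\sum_{i\ge0}2^{-i/2}\nu(B(x,r))\ls\nu(B(x,r)).
\]
Now let $E$ be a bounded null set and let $O\supset E$ be open. By the Besicovitch covering theorem, $E$ is covered by countably many such balls, contained in $O$ and with bounded overlap. Hence the outer measure of $Y(E)$ is at most $C\nu(O)$. Since $\nu(E)=0$, this can be made arbitrarily small.\hfill$\Box$

\end{document}
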